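# The asymptotic dimension of the curve graph and of its disintegration tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bestvina, Bromberg and Rasmussen study a tower of hyperbolic graphs $\mathcal C_m\to\dots\to\mathcal C_0$ whose top is quasi-isometric to the curve graph $\mathcal C$ of a surface of genus $g$ with $p$ punctures. They prove $\operatorname{asdim}\mathcal C_k\le k+1$ and ask whether equality holds. We prove that it holds for all $k<3g-3+p$, and that it fails at the top of the tower for all but two surfaces of positive genus. We show that $\operatorname{asdim}\mathcal C=3g-3+p$ when $g\le2$, and that $3g-3+p\le\operatorname{asdim}\mathcal C\le4g-5+p$ when $g\ge2$. The same statements, lowered by one, hold for the dimension of the ending lamination space.

## 1. Introduction

Let $\Sigma$ be an orientable surface of genus $g$ with $p$ punctures, and assume $\xi=3g-3+p\ge2$. Write $\mathcal C$ for its curve graph, $\mathrm{Mod}$ for its mapping class group, and $\mathcal{EL}\cong\partial\mathcal C$ for its ending lamination space. Harer [Har] showed that the virtual cohomological dimension $\mathrm{vcd}$ of $\mathrm{Mod}$ is $p-3$ if $g=0$, is $4g-5$ if $p=0$, and is $4g-4+p$ otherwise.

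The *index* of a train track $\tau$ is the codimension in $\mathcal{PML}$ of the polyhedron $P(\tau)$ of laminations it carries. The graph $\mathcal C_k$ has the same vertices as $\mathcal C$, and two curves are adjacent if some track of index $>k$ carries both. These graphs go back to Hamenstädt.

The main theorem of Bestvina, Bromberg and Rasmussen [BBR] describes the tower $\mathcal C_m\to\dots\to\mathcal C_0$. Here $m=\mathrm{vcd}$, except that $m=\mathrm{vcd}-1$ when $g=0$ or $(g,p)\in\{(1,2),(2,0)\}$. We use the following parts of their theorem and its corollary.

* **(B1)** Each $\mathcal C_k$ is hyperbolic. The map $\mathcal C\to\mathcal C_k$ is Lipschitz and *alignment-preserving*: the image of a geodesic lies uniformly close to a geodesic with the same endpoints. For $k=m$ it is a quasi-isometry.
* **(B2)** $\partial\mathcal C_k$ is homeomorphic to the subspace $\mathcal{EL}_k\subset\mathcal{EL}$ of laminations carried by no track of index $>k$.
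* **(B3)** $\operatorname{asdim}\mathcal C_k\le k+1$.

They ask whether equality holds in (B3).

### Previous results

Bell and Fujiwara [BF] proved that $\operatorname{asdim}\mathcal C$ is finite. The best upper bound I know of is $m+1$. It is due to Bestvina and Bromberg [BB] and is recovered in [BBR].

Gabai [Ga] proved that $\mathcal{EL}$ is $(\xi-2)$-connected and $(\xi-2)$-locally connected. He showed $\dim\mathcal{EL}\ge\xi-1$ for $g\le1$, with equality for $g=0$. These results determine $\operatorname{asdim}\mathcal C$ for punctured spheres, and for $(g,p)=(1,2),(2,0)$, whose curve graphs are those of punctured spheres.

Hamenstädt [Ham] recently proved $\dim\mathcal{EL}\le\mathrm{vcd}-1$. She expects this to be sharp. She leaves open whether it also holds for the capacity dimension $\operatorname{cdim}$, which is what a bound on $\operatorname{asdim}\mathcal C$ requires.

### New results

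Put $D=\xi+\max\{0,g-2\}$. Thus $D=3g-3+p$ for $g\le2$, and $D=4g-5+p$ for $g\ge2$.

**Theorem.** *For every $\Sigma$ and every $0\le k\le m$,*
$$\min\{k+1,\xi\}\le\dim\partial\mathcal C_k+1\le\operatorname{cdim}\partial\mathcal C_k+1=\operatorname{asdim}\mathcal C_k\le\min\{k+1,D\}.$$
*Moreover, $\operatorname{asdim}\mathcal C_k$ is the least number of trees in whose product $\mathcal C_k$ embeds quasi-isometrically.*

This has the following consequences.

1. On every surface, $\operatorname{asdim}\mathcal C_k=k+1$ and $\dim\partial\mathcal C_k=k$ for all $k<3g-3+p$.
2. If $g\le2$, the whole tower is determined: $\operatorname{asdim}\mathcal C_k=\min\{k+1,\xi\}$. In particular, $\operatorname{asdim}\mathcal C=3g-3+p$ and $\dim\mathcal{EL}=3g-4+p$.
3. Equality in (B3) fails at $k=m$ unless $g=0$ or $(g,p)\in\{(1,2),(2,0)\}$.
4. Hamenstädt's bound holds for capacity dimension. It is not sharp when $g\ge2$ and $p\ge1$, since then $\dim\mathcal{EL}\le\mathrm{vcd}-2$.

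For $\operatorname{asdim}\mathcal C$ the comparison is as follows.

| Surface | Previous upper bound | This paper |
|---|---|---|
| $g=1,\ p\ge3$ | $p+1$ | exactly $p$ |
| $g=2,\ p\ge1$ | $p+5$ | exactly $p+3$ |
| $g\ge3,\ p=0$ | $4g-4$ | between $3g-3$ and $4g-5$ |
| $g\ge3,\ p\ge1$ | $4g-3+p$ | between $3g-3+p$ and $4g-5+p$ |

For $g\ge3$ and $k\ge\xi$ I do not determine the exact value. The remaining gap is at most $g-2$, independently of $p$.

Sections 2 and 3 prove the upper bound. Sections 4 and 5 prove the lower bound and are independent of Sections 2 and 3.

## 2. From covers of a space to covers of a boundary

A cover of a metric space is *uniform*, with *Lebesgue number* $c>0$, if every ball of radius $c$ lies in a member. We have $\operatorname{asdim}X\le N$ if $X$ has covers of finite mesh, multiplicity $\le N+1$, and arbitrarily large Lebesgue number. We have $\operatorname{cdim}Z\le N$ if there is $c>0$ such that, for all small $\rho>0$, the space $Z$ has a cover of mesh $\le\rho$, multiplicity $\le N+1$, and Lebesgue number $c\rho$. Always $\dim Z\le\operatorname{cdim}Z$. Products carry the maximum metric.

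Graphs are connected and need not be locally finite. For a hyperbolic graph $Y$ with base vertex $o$, write $(\cdot|\cdot)$ for the Gromov product. Fix a visual metric on $\partial Y$, so that for some $a,b>1$,
$$b^{-1}a^{-(z|z')}\le d(z,z')\le b\,a^{-(z|z')}.$$
The graph $Y$ is *visual* if for each vertex $y$ there is $z\in\partial Y$ with $d(o,y)-(y|z)$ uniformly bounded.

**Buyalo's theorem** [Bu1, Bu2]. *If $Y$ is visual, it embeds quasi-isometrically in a product of $\operatorname{cdim}\partial Y+1$ metric trees. In particular, $\operatorname{asdim}Y\le\operatorname{cdim}\partial Y+1$.*

The graphs $\mathcal C$ and $\mathcal C_k$ are visual, because the translates of one bi-infinite quasi-geodesic pass uniformly close to every vertex.

We need an inequality in the other direction. The idea of mapping $\partial Y\times[0,1]$ into the space is standard for covering dimension [BL, Proposition 6.5]. For bounded degree graphs, see also [HMT, Proposition 3.18]. We use a version that is uniform over all scales.

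**Lemma 2.1.** *Let $(Z,d)$ be a nonempty metric space, and put $Z_\rho=(Z,d/\rho)$. Suppose that for every $\varepsilon>0$ there is $c>0$ such that, for all $\rho\in(0,1]$, the space $Z_\rho\times[0,1]$ has a cover of mesh $\le\varepsilon$, multiplicity $\le N+1$, and Lebesgue number $c$. Then $\operatorname{cdim}Z\le N-1$.*

*Proof.* The Samuel compactification $uM$ of a metric space $M$ is the spectrum of its algebra of bounded uniformly continuous functions. We use two classical facts.

* We have $\dim uM\le q$ if and only if every finite uniform cover of $M$ has a finite uniform refinement of multiplicity $\le q+1$ [Is, Chapter V].
* For a nonempty compact Hausdorff space $Q$, we have $\dim(Q\times[0,1])=\dim Q+1$ [Mo].

Let $M$ be the disjoint union of the spaces $Z_\rho$, with metrics truncated at $1$ and with different copies at distance $1$. By hypothesis, $M\times[0,1]$ has uniform covers of multiplicity $\le N+1$ and arbitrarily small mesh. Merging members turns such a cover into a finite refinement of any given finite uniform cover. Hence $\dim u(M\times[0,1])\le N$.

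A bounded uniformly continuous function on $M\times[0,1]$ is the same thing as a norm-continuous path of such functions on $M$. Therefore $u(M\times[0,1])=uM\times[0,1]$, and $\dim uM\le N-1$.

Now take a uniform cover of $M$ of mesh $\le1/2$ and multiplicity $\le N+1$. The standard partition of unity gives a Lipschitz map to its nerve. Pull back the open stars of the barycentric subdivision, and shrink the resulting sets slightly. This gives a uniform refinement $\mathcal V_0\cup\dots\cup\mathcal V_N$ in which distinct members of each $\mathcal V_i$ are a definite distance apart.

The sets $V_i=\bigcup\mathcal V_i$ form a finite uniform cover. So there is a uniform cover by sets $W_i\subset V_i$ of multiplicity $\le N$. The sets $W_i\cap V$, for $V\in\mathcal V_i$, form a uniform cover of $M$ of mesh $\le1/2$ and multiplicity $\le N$. Its restrictions to the copies $Z_\rho$ are the required covers of $Z$. ∎

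**Definition 2.2.** A Lipschitz map $f$ from a graph $X$ to a hyperbolic graph $Y$ *has collars* if there is $L\ge1$ with the following property. For every $r\in\mathbb N$ there is $T$ such that, for every integer $t\ge0$, there is a map $\kappa:\partial Y\times\{0,\dots,r\}\to X$ satisfying:

* **(C1)** $d(\kappa(z,s),\kappa(z',s'))\le L$ whenever $(z|z')\ge t+T$ and $|s-s'|\le1$.
* **(C2)** $d(\kappa(z,s),\kappa(z',0))\ge s/L-L$ for all $z,z',s$.
* **(C3)** $(f\kappa(z,s)\,|\,z)\ge t-L$ for all $z,s$.

**Lemma 2.3.** *Suppose $f:X\to Y$ has collars and $\partial Y\ne\emptyset$. Assume either that $\operatorname{asdim}X\le N$, or that $X$ is a Cayley graph of a group $G$ with a finite $N$-dimensional $K(G,1)$. Then $\operatorname{cdim}\partial Y\le N-1$.*

*Proof.* Given $r$ and $t$, equip $P=\partial Y\times[0,r]$ with the metric
$$d_P=\max\{b\,a^{t+T}d(z,z'),\ |s-s'|\}.$$
Extend $\kappa$ by $\kappa(z,s)=\kappa(z,\lfloor s\rfloor)$. By (C1), points at distance $\le1$ in $P$ have images at distance $\le L$.

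*Claim.* There are $c_0,M_0>0$, independent of $r$ and $t$, and a cover $\mathcal U$ of $P$ of multiplicity $\le N+1$ and Lebesgue number $c_0$, with $\operatorname{diam}\kappa(U)\le M_0$ for all $U\in\mathcal U$.

If $\operatorname{asdim}X\le N$, pull back a fixed cover of $X$ with Lebesgue number $>L$.

In the group case, for $x\in G$ and $u\in P$ put
$$\phi_x(u)=\max\{0,\,1-d_P(u,\kappa^{-1}(x))\}.$$
Then $\phi_{\kappa(u)}(u)=1$, and $\phi_x(u)>0$ implies $d(x,\kappa(u))\le L$. After normalization, these functions define a map from $P$ to the Rips complex $R$ of $G$ at scale $2L$. Its Lipschitz constant depends only on the cardinality of an $L$-ball in $G$.

Let $E$ be the universal cover of a finite $N$-dimensional simplicial $K(G,1)$. Since $G$ is torsion-free, it acts freely on $R$, so there is an equivariant continuous map $R\to E$. The preimages of the open vertex stars cover $R$ with multiplicity $\le N+1$. Both actions are proper and cocompact, so this cover is uniform and has finite mesh. Pulling it back to $P$ proves the claim.

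Suppose $(z,s)$ and $(z',s')$ lie in one member of $\mathcal U$. By (C1) and (C2),
$$\lfloor s\rfloor/L-L\le d(\kappa(z,s),\kappa(z',0))\le M_0+Ls',$$
and symmetrically. Using also (C3) and hyperbolicity, we obtain a constant $M_1$, independent of $r$ and $t$, with
$$|\log(1+s)-\log(1+s')|\le M_1,\qquad (z|z')\ge t-M_1.$$

Given $\varepsilon$, choose $r$ with $M_1/\log(1+r)\le\varepsilon$. Identify $[0,r]$ with $[0,1]$ by $s\mapsto\log(1+s)/\log(1+r)$. Given $\rho\in(0,1]$, take the least $t\ge0$ with $b\,a^{M_1-t}\le\varepsilon\rho$. Then $\mathcal U$ has mesh $\le\varepsilon$ in $(\partial Y)_\rho\times[0,1]$. Since $a^t\rho$ is bounded above independently of $\rho$, its Lebesgue number there is bounded below independently of $\rho$. Apply Lemma 2.1. ∎

In the next two proofs, $O(1)$ denotes a bound independent of $r,s,t,T,z,z'$ and of any subsurface involved.

**Proposition 2.4.** *Let $f:X\to Y$ be a Lipschitz, coarsely surjective, alignment-preserving map of hyperbolic graphs, with $\partial Y\neq\emptyset$. Then $\operatorname{cdim}\partial Y\le\operatorname{asdim}X-1$.*

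*Proof.* We show that $f$ has collars. Let triangles in $X$ be $\delta$-slim. We may assume $o=f(e)$ for a vertex $e$, and $r>3\delta+1$.

Let $A$ be the union of all geodesics from $e$ to vertices $x$ with $d(o,fx)\le t$. Then $A$ is $\delta$-quasiconvex, and $f(A)\subset B(o,t+O(1))$. For $z\in\partial Y$, choose $x_z\in X$ with $(fx_z|z)\ge t+T$, and let $p_z\in A$ be nearest to $x_z$. Let $\kappa(z,s)$ be the point of $[p_z,x_z]$ at distance $s$ from $p_z$. It exists if $T$ is large in terms of $r$.

We have $d(\kappa(z,s),A)=s$, which gives (C2). Since $\kappa(z,\cdot)$ is a geodesic, it suffices to check (C1) and (C3) for $s=s'>3\delta$.

If $(z|z')\ge t+T$, then $f([x_z,x_{z'}])$ avoids $B(o,t+T-O(1))$. For large $T$, the geodesic $[x_z,x_{z'}]$ is therefore more than $r+2\delta$ from $A$. Consider the quadrilateral $p_z,x_z,x_{z'},p_{z'}$. The point $\kappa(z,s)$ is more than $2\delta$ from both $[x_z,x_{z'}]$ and $[p_z,p_{z'}]$, so it is within $2\delta$ of $[p_{z'},x_{z'}]$. Comparing distances to $A$ puts it within $4\delta$ of $\kappa(z',s)$. This gives (C1).

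In the triangle $e,p_z,x_z$, the point $\kappa(z,s)$ is within $\delta$ of $[e,x_z]$. Its image is thus within $O(1)$ of $[o,fx_z]$. The image is also more than $t$ from $o$, because $\kappa(z,s)\notin A$. This gives (C3). ∎

## 3. The upper bound

### The mapping class group

Give $G=\mathrm{Mod}$ a word metric. For essential connected subsurfaces $W$ other than pants, including annuli and $\Sigma$, let $\pi_W:G\to\mathcal C(W)$ be the subsurface projection. Write $d_W$ for the induced distance. We use the following standard facts. The first three are from [MM]; the last is [BHS, Lemmas 5.5 and 6.2].

* *Distance formula.* The graphs $\mathcal C(W)$ are uniformly hyperbolic, and the maps $\pi_W$ are uniformly Lipschitz. For every large threshold, $d(x,y)$ agrees, up to multiplicative and additive constants, with the sum of those $d_W(x,y)$ that exceed the threshold.
* *Hierarchy paths.* Any two points of $G$ are joined by a uniform quasi-geodesic whose projections are uniform unparametrized quasi-geodesics.
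* *Bounded geodesic image.* There is $E$ such that $d_W(x,y)\le E$ whenever $W\ne\Sigma$ and a geodesic $[\pi_\Sigma x,\pi_\Sigma y]$ stays at distance $\ge E$ from $\partial W$.
* *Hulls and gates.* Every nonempty $B\subset G$ has a hull $H(B)\supset B$. Each $\pi_WH(B)$ is uniformly quasiconvex, and is at uniformly bounded Hausdorff distance from the union of the geodesics joining points of $\pi_WB$. Every $x\in G$ has a *gate* in $H(B)$. For each $W$, the gate projects uniformly close to a point of $\pi_WH(B)$ nearest to $\pi_Wx$.

**Proposition 3.1.** *The map $\pi_\Sigma:G\to\mathcal C$ has collars.*

*Proof.* Put $o=\pi_\Sigma(1)$ and $A_0=H(\{x:d_\Sigma(1,x)\le t\})$. For $1\le s\le r$, let $A_s$ be the hull of the $s$-neighbourhood of $A_0$. Choose $x_z\in G$ with $(\pi_\Sigma x_z|z)\ge t+T$, and let $\kappa(z,s)$ be the gate of $x_z$ in $A_s$.

The sets $\pi_\Sigma A_s$ lie in $B(o,t+c_r)$ for some $c_r$ depending only on $r$. We take $T$ large in terms of $r$ and $c_r$.

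*(C1).* For every $W$, the sets $\pi_WA_s$ and $\pi_WA_{s+1}$ are at Hausdorff distance $O(1)$. Hence $d_W(\kappa(z,s),\kappa(z,s+1))=O(1)$.

Now suppose $(z|z')\ge t+T$. Then $[\pi_\Sigma x_z,\pi_\Sigma x_{z'}]$ avoids $B(o,t+T-O(1))$, so it has bounded projection to $\pi_\Sigma A_s$. For $W\neq\Sigma$, bounded geodesic image gives two cases:

* If $d(o,\partial W)\le t+T/2$, then $d_W(x_z,x_{z'})\le E$.
* Otherwise, $\operatorname{diam}\pi_WA_s\le E$.

Thus $d_W(\kappa(z,s),\kappa(z',s))=O(1)$ for every $W$. The distance formula gives (C1).

*(C2).* Write $x=x_z$, $y_0=\kappa(z,0)$ and $w=\kappa(z,s)$, and let $q\in A_0$. On a hierarchy path from $y_0$ to $x$, choose $y$ with $s-O(1)\le d(y_0,y)\le s$. Then $y\in A_s$, so for every $W$,
$$\begin{aligned}d_W(x,w)&\le d_W(x,y)+O(1)\\&\le d_W(x,y_0)-d_W(y_0,y)+O(1)\\&\le d_W(x,q)-d_W(y_0,y)+O(1).\end{aligned}$$
The first and third inequalities use the gate property, and the second uses the hierarchy path. It follows that $d_W(w,q)\ge d_W(y_0,y)-O(1)$. The distance formula, applied with two different thresholds, gives $d(w,q)\ge s/L-L$ for a uniform $L$.

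*(C3).* Since $\pi_\Sigma$ is coarsely surjective, $\pi_\Sigma A_s$ coarsely contains $B(o,t)$. Hence $d_\Sigma(w,x)\le d_\Sigma(1,x)-t+O(1)$, and so $d_\Sigma(1,w)\ge t-O(1)$. Therefore $(\pi_\Sigma w|\pi_\Sigma x)\ge t-O(1)$, and (C3) follows. ∎

**Corollary 3.2.** *We have $\operatorname{cdim}\partial\mathcal C\le\mathrm{vcd}-1$ and $\operatorname{asdim}\mathcal C\le\mathrm{vcd}$.*

*Proof.* A torsion-free finite-index subgroup of $\mathrm{Mod}$ has a finite classifying space, given by the thick part of Teichmüller space. If $\mathrm{vcd}\ge3$, it therefore has a finite classifying space of dimension $\mathrm{vcd}$ [Br, Theorem VIII.7.1]. Having collars is unaffected by passing to this subgroup. Apply Lemma 2.3 and Buyalo's theorem.

The remaining cases are $(g,p)=(0,5),(1,2)$. There $\mathrm{vcd}=m+1$, so the claims follow from (B3) and Proposition 2.4. ∎

### Adding a puncture

For a surface $S$ of genus $\ge2$, let $\mathcal N(S)\subset\mathcal C(S)$ be the subgraph spanned by the nonseparating curves, with its own path metric. It is connected and hyperbolic, and it is quasi-isometric to $\mathcal C(S)$ when $S$ is closed. It is also hierarchically hyperbolic, with the inclusion into $\mathcal C(S)$ as one of its projections. For these facts see [Vo, Theorem 1.1 and §2.3].

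By the Morse lemma, geodesics of $\mathcal N(S)$ are uniformly close to hierarchy paths, which exist by [BHS, Theorem 4.4]. Thus $\mathcal N(S)\to\mathcal C(S)$ is alignment-preserving. It is also Lipschitz and coarsely surjective.

**Proposition 3.3.** *If $\dot S=S\smallsetminus\{*\}$, then $\operatorname{asdim}\mathcal N(\dot S)\le\operatorname{asdim}\mathcal N(S)+1$.*

*Proof.* Filling in the puncture gives a $1$-Lipschitz map $\Pi:\mathcal N(\dot S)\to\mathcal N(S)$. By the Hurewicz theorem of Bell and Dranishnikov [BD], it suffices to show that, for each $R$, the sets $\Pi^{-1}B(\gamma,R)$ have asymptotic dimension $\le1$ uniformly in $\gamma$. Let $d$ denote the metric of $\mathcal N(\dot S)$.

*Step 1: the fibres.* Fix a hyperbolic metric on $S$ and a lift $\tilde*\in\mathbb H^2$ of $*$. A *$\gamma$-region* is a component of the complement in $\mathbb H^2$ of the lifts of the geodesic $\gamma$. These regions are the vertices of the dual tree $T_\gamma$.

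Given a vertex $c$ of $\mathcal N(\dot S)$, straighten it to the geodesic $\gamma=\Pi(c)$ by an isotopy of $S$. The lifted isotopy moves $\tilde*$ into a $\gamma$-region $U$. By Kent, Leininger and Schleimer [KLS, Theorem 7.1], this identifies the graph $\Pi^{-1}(\gamma)$ with $T_\gamma$. Write $c=(\gamma,U)$. We need two observations.

* If $(\gamma,U)$ and $(\gamma',U')$ are adjacent, then $\overline U\cap\overline{U'}\ne\emptyset$. For $\gamma=\gamma'$ this is adjacency in $T_\gamma$. Otherwise a single isotopy straightens both curves.
* Call $w\in\mathbb H^2$ *generic* if it lies on no lift of a closed geodesic. For generic $w$, let $s_w(\beta)$ be $\beta$ paired with the $\beta$-region containing $w$. The section $s_w:\mathcal N(S)\to\mathcal N(\dot S)$ is $1$-Lipschitz, because it is induced by one homeomorphism whose lift takes $w$ to $\tilde*$.

Every vertex $(\beta,U)$ equals $s_w(\beta)$ for generic $w\in U$. Hence $\Pi^{-1}B(\gamma,R)$ lies within distance $R$ of $T_\gamma$. It remains to cover $(T_\gamma,d)$.

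*Step 2: every segment $[u,v]$ of $T_\gamma$ has $d$-diameter $\le4d(u,v)$.* Let $c_i=(\gamma_i,U_i)$, for $0\le i\le\ell$, be a geodesic from $u$ to $v$ in $\mathcal N(\dot S)$. Let $y=(\gamma,V)$ be an interior vertex of $[u,v]$. The region $V$ separates $U_0$ from $U_\ell$, and $\bigcup\overline{U_i}$ is connected. So some $U_i\cap V$ is a nonempty open set. For a generic point $w$ in it,
$$d(c_i,y)=d(s_w\gamma_i,s_w\gamma)\le i.$$
Thus $d(u,y)\le2\ell$.

*Step 3: the cover.* This is a discrete form of the fact that trees of bounded turning have Nagata dimension at most one; compare [FG].

Fix $\lambda\ge1$ and a root of $T_\gamma$. The root is the *leader* of generation $0$. Given a leader $x$ of generation $j$, follow each descending path from $x$ to its first vertex at $d$-distance $>4\lambda$ from $x$, if there is one. These vertices are leaders of generation $j+1$. The generation of any vertex is that of the last leader on its path from the root.

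For a leader $x$ of even generation $j$, let $Q(x)$ consist of its descendants of generations $j+1$ and $j+2$. Add the vertices of generation $0$ to $Q(\text{root})$. These sets cover $T_\gamma$ and have diameter $\le6(4\lambda+1)$. Colour $Q(x)$ by $j/2$ modulo $2$.

Let $u\in Q(x)$ and $v\in Q(x')$ lie in distinct sets of one colour, whose leaders have generations $j\le j'$. Either $j=j'$ or $j+4\le j'$. In both cases $u$ is not a descendant of $x'$. So $[u,v]$ contains $x'$ and a leader of the next generation below $x'$. Its diameter exceeds $4\lambda$, and Step 2 gives $d(u,v)>\lambda$. ∎

**Corollary 3.4.** *We have $\operatorname{asdim}\mathcal C\le D$.*

*Proof.* If $g\le1$ or $p=0$, then $D=\mathrm{vcd}$ and Corollary 3.2 applies. Otherwise, Corollary 3.2 for the closed surface of genus $g$ and $p$ applications of Proposition 3.3 give $\operatorname{asdim}\mathcal N(\Sigma)\le4g-5+p=D$. Proposition 2.4 gives $\operatorname{cdim}\partial\mathcal C\le D-1$. Apply Buyalo's theorem. ∎

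## 4. A vanishing theorem for non-filling laminations

Put $n=\xi-1$, so that $\mathcal{PML}\cong S^{2n+1}$. The non-filling laminations contain cells of dimension $2n$. We show that they nevertheless behave cohomologically like a set of dimension $n$.

Cohomology is Čech cohomology with rational coefficients. We use its continuity under nested intersections of compact sets. We also use $H^i(A,B)=H^i_c(A\smallsetminus B)$ for compact pairs.

### Laminations

See [CB, PH] for background. Fix a complete finite-area hyperbolic metric on $\Sigma$. Laminations are compact geodesic laminations, viewed as subsets of the unit tangent bundle. They all lie in one compact set. A *curve* is a simple closed geodesic.

Let $\mathrm{Min}$ be the set of minimal laminations, including curves. A non-closed $\lambda\in\mathrm{Min}$ fills an open subsurface $W(\lambda)$ with geodesic boundary. Let $\partial\lambda$ be the set of boundary curves of $W(\lambda)$. It is empty exactly when $\lambda$ is filling. The components of $W(\lambda)\smallsetminus\lambda$ are ideal polygons, once-punctured ideal polygons, and crowns along $\partial\lambda$. For a curve $\gamma$, put $\partial\gamma=\emptyset$.

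A recurrent leaf of a lamination lies in a minimal sublamination. The support of a measured lamination is a finite disjoint union of minimal laminations, its *components*. If $\mu_i\to\mu$ in $\mathcal{PML}$, every Hausdorff limit of the supports contains the support of $\mu$.

Say that $\lambda_i$ *approaches* $\nu\in\mathrm{Min}$, written $\lambda_i\rightsquigarrow\nu$, if the minimal distance $\operatorname{dist}(\lambda_i,\nu)$ in the unit tangent bundle tends to $0$. By minimality, this means that every subsequential Hausdorff limit of $\lambda_i$ contains $\nu$.

**Lemma 4.1.** *Let $\lambda_i,\mu_i,\nu\in\mathrm{Min}$.*

(a) *If $\delta_i\in\partial\lambda_i$ are pairwise distinct and $\delta_i\rightsquigarrow\nu$, then $\lambda_i\rightsquigarrow\nu$.*

(b) *Suppose $\nu$ is not a curve and $\lambda_i\rightsquigarrow\nu$. If each $\mu_i$ meets $W(\nu)$ and does not cross $\lambda_i$, then $\mu_i\rightsquigarrow\nu$.*

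*Proof.* (a) Fix $\varepsilon>0$ and $\ell>\operatorname{Area}(\Sigma)/\varepsilon$. The lengths of the $\delta_i$ tend to infinity. So for large $i$, the curve $\delta_i$ has an embedded subarc of length $\ell$ whose tangent vectors are all $\varepsilon$-close to $\nu$.

Draw the perpendiculars from this arc into the adjacent crown, stopping when they reach $\lambda_i$. They are disjoint, so by area one of them has length $<\varepsilon$. Disjoint geodesics that pass close to each other are nearly tangent there. Letting $\varepsilon\to0$ proves (a).

(b) A complete geodesic that meets $W(\nu)$ also meets it outside a fixed thin collar of $\partial\nu$. Hence any subsequential Hausdorff limit $\Lambda$ of $\mu_i$ has a leaf meeting $W(\nu)$. This leaf does not cross $\nu$, since $\mu_i$ does not cross $\lambda_i$. It is therefore a leaf of $\nu$, or it runs out a spike of a component of $W(\nu)\smallsetminus\nu$. In both cases $\nu\subset\Lambda$. ∎

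### Stable sets

Call $\mathcal M\subset\mathrm{Min}$ *stable* if:

* **(S1)** it contains every minimal lamination approached by a sequence in $\mathcal M$;
* **(S2)** it contains $\partial\lambda$ for every $\lambda\in\mathcal M$.

Intersections and finite unions of stable sets are stable. For a curve $\gamma$, the set $\mathcal B_\gamma$ of minimal laminations that do not cross $\gamma$ is stable.

Let $|\mathcal M|\subset\mathcal{PML}$ consist of the points all of whose components lie in $\mathcal M$. Condition (S1) makes $|\mathcal M|$ compact. Also $|\bigcap\mathcal M_\alpha|=\bigcap|\mathcal M_\alpha|$.

For $\mathcal X\subset\mathrm{Min}$, let $\mathcal X'\supset\mathcal X$ be the set of minimal laminations approached by sequences in $\mathcal X$. The smallest stable set containing $\mathcal X$ is
$$\langle\mathcal X\rangle=\mathcal X'\cup\bigcup_{\lambda\in\mathcal X'}\partial\lambda.\tag{1}$$
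To check (S1), note that a sequence in the right side has a subsequence that lies in $\mathcal X'$, or is constant, or consists of distinct boundary curves. Lemma 4.1(a) handles the last case. In particular, every non-closed member of $\langle\mathcal X\rangle$ is approached by a sequence in $\mathcal X$.

The next proof is modelled on the Baire category proof of the countable sum theorem in dimension theory.

**Proposition 4.2.** *Let $\mathcal A\subset\mathcal M$ be stable sets with the same filling members. Suppose $\mathcal M$ contains at most $q$ pairwise disjoint curves. Then $H^i(|\mathcal M|,|\mathcal A|)=0$ for all $i\ge q$.*

*Proof.* We induct on $q$. If $q=0$, then by (S2) all members of $\mathcal M$ fill, so $\mathcal M=\mathcal A$.

Let $i\ge q\ge1$, and suppose $0\ne u\in H^i(|\mathcal M|,|\mathcal A|)$. By continuity and Zorn's lemma, we may assume that $\mathcal M$ is minimal among the stable sets containing $\mathcal A$ on which $u$ is nonzero. We will find a stable set $\mathcal M_0$ with
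$$\mathcal A\subset\mathcal M_0\subsetneq\mathcal M,\qquad H^i_c(|\mathcal M|\smallsetminus|\mathcal M_0|)=0.\tag{2}$$
The exact sequence of the triple then shows that $u$ is nonzero on $\mathcal M_0$, a contradiction.

Let $\mathcal X$ consist of the members of $\mathcal M\smallsetminus\mathcal A$ that are not boundary curves of members of $\mathcal M$. Every other member of $\mathcal M\smallsetminus\mathcal A$ lies in $\partial\lambda$ for some $\lambda\in\mathcal X$. In particular $\mathcal X\neq\emptyset$. In the unit tangent bundle, put
$$O=\overline{\textstyle\bigcup\mathcal X}\smallsetminus\overline{\textstyle\bigcup\mathcal A}.$$
This space is locally compact, and it contains $\bigcup\mathcal X$ as a dense subset. Hence the vectors that are recurrent under the geodesic flow form a dense $G_\delta$ in $O$.

A recurrent $v\in O$ is tangent to a Hausdorff limit of members of $\mathcal X$, and hence to a minimal lamination $\lambda_v\in\mathcal M\smallsetminus\mathcal A$. This lamination does not fill. If $\lambda_v$ is a curve, put $\gamma_v=\lambda_v$. Otherwise choose $\gamma_v\in\partial\lambda_v$.

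Sort the recurrent vectors into countably many classes, according to $\gamma_v$ and to whether $\lambda_v$ is a curve. By Baire's theorem, one class is dense in a nonempty open set $O'\subset O$. Choose $v\in O'$ in that class, and put $\nu=\lambda_v$ and $\gamma=\gamma_v$. Every sequence in $\mathcal X$ that approaches $\nu$ eventually meets $O'$. No sequence in $\mathcal A$ approaches $\nu$.

In both cases below we use the following fact. A measured lamination that does not cross $\gamma$ decomposes uniquely and continuously as $\mu+t\gamma$, with $t\ge0$ and $\mu$ disjoint from $\gamma$.

*Case 1: $\nu=\gamma$.* Then every vector of $O'$ is tangent to $\gamma$. So every sequence in $\mathcal X$ that approaches $\gamma$ is eventually equal to $\gamma$. In particular $\gamma\in\mathcal X$. By Lemma 4.1(a), no sequence of distinct boundary curves of members of $\mathcal X$ approaches $\gamma$ either. Therefore $\mathcal M_0=\mathcal M\smallsetminus\{\gamma\}$ is stable.

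The stable set $\mathcal L=\mathcal M_0\cap\mathcal B_\gamma$ has no filling members and contains at most $q-1$ pairwise disjoint curves. By induction, applied to the pair $\emptyset\subset\mathcal L$, we have $H^{i-1}(|\mathcal L|)=0$.

The set $|\mathcal M|\smallsetminus|\mathcal M_0|$ consists of the classes $[\gamma+\mu]$, where $\mu=0$ or $[\mu]\in|\mathcal L|$. If $\mathcal L$ is empty, this is a point. Otherwise it is the open cone on $|\mathcal L|$, whose group $H^i_c$ is $\widetilde H^{i-1}(|\mathcal L|)=0$. So (2) holds.

*Case 2: $\gamma\in\partial\nu$.* Crossing $\gamma$ is an open condition, so no geodesic tangent to a vector of $O'$ crosses $\gamma$. Thus every sequence in $\mathcal X$ that approaches $\nu$ eventually lies in $\mathcal B_\gamma$. By Lemma 4.1(a) and the stability of $\mathcal B_\gamma$, the same holds for every sequence in $\mathcal M$ that approaches $\nu$.

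Let $\mathcal U=\{\lambda\in\mathcal M:\operatorname{dist}(\lambda,\nu)<\varepsilon\}$. For small $\varepsilon$, the set $\mathcal U$ misses $\mathcal A\cup\{\gamma\}$, and

> every member of $\mathcal M$ that crosses $\gamma$ crosses every member of $\mathcal U$.

Indeed, otherwise there are $\lambda_j\rightsquigarrow\nu$ and $\mu_j\in\mathcal M$ such that $\mu_j$ crosses $\gamma$ but not $\lambda_j$. Then $\mu_j$ meets $W(\nu)$, so $\mu_j\rightsquigarrow\nu$ by Lemma 4.1(b). This contradicts the previous paragraph.

Put $\mathcal M_0=\langle\mathcal M\smallsetminus\mathcal U\rangle$. It contains $\mathcal A$ and $\gamma$, and by (1) it does not contain $\nu$. A point of $|\mathcal M|\smallsetminus|\mathcal M_0|$ has a component in $\mathcal U$, so none of its components crosses $\gamma$. Changing its weight on $\gamma$ to any value in $[0,\infty)$ keeps it in $|\mathcal M|\smallsetminus|\mathcal M_0|$. Hence
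$$|\mathcal M|\smallsetminus|\mathcal M_0|\cong Q\times[0,\infty),$$
where $Q$ is the subset on which that weight is zero. Such a product has zero compactly supported cohomology. So (2) holds. ∎

Taking $q=\xi=n+1$ gives the following.

**Corollary 4.3.** *If $\mathcal A\subset\mathcal M$ are stable and have the same filling members, then $H^d(|\mathcal M|)\to H^d(|\mathcal A|)$ is surjective for $d\ge n$ and bijective for $d>n$.*

## 5. The lower bound

We find a nonzero cohomology class and extend it over a neighbourhood of everything outside $\mathcal{EL}_k$. Handling the unwanted sets one at a time is dual to Gabai's method of pushing maps off them [Ga].

**Lemma 5.1.** *For $n\le d\le2n+1$ there is a stable set $\mathcal A$ with $H^d(|\mathcal A|)\ne0$.*

*Proof.* For $d=2n+1$, take $\mathcal A=\mathrm{Min}$. We proceed downwards. Suppose $d\ge n$ and $0\ne u\in H^{d+1}(|\mathcal M|)$. As before, take $\mathcal M$ minimal among the stable sets on which $u$ is nonzero.

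The set $\mathcal M$ has two distinct filling members $\nu_1,\nu_2$. Otherwise Corollary 4.3 would identify $H^{d+1}(|\mathcal M|)$ with the cohomology of the empty set, or of the simplex $|\{\nu\}|$ of measures on a single lamination.

Put $\mathcal M_j=\langle\{\lambda\in\mathcal M:\operatorname{dist}(\lambda,\nu_j)\ge\varepsilon\}\rangle$. By (1) we have $\nu_j\notin\mathcal M_j$, so $u$ vanishes on $|\mathcal M_j|$. Since $\nu_1$ crosses $\nu_2$, for small $\varepsilon$ no lamination is within $\varepsilon$ of both. Hence $|\mathcal M|=|\mathcal M_1|\cup|\mathcal M_2|$. The Mayer–Vietoris sequence gives $H^d(|\mathcal M_1\cap\mathcal M_2|)\neq0$. ∎

**Lemma 5.2.** *Let $\mathcal A$ be stable, $d\ge n$, and $u\in H^d(|\mathcal A|)$. Then $u$ extends to $|\mathcal M|$ for some stable $\mathcal M\supset\mathcal A$ such that $|\mathcal M|$ is a neighbourhood of $|\mathcal A|$.*

*Proof.* Fix a metric on $\mathcal{PML}$. Let $\mathcal M_j$ be the stable set generated by the components of all points within $1/j$ of $|\mathcal A|$. Put $\mathcal M_\infty=\bigcap\mathcal M_j$.

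Suppose $\nu\in\mathcal M_\infty$ fills. By (1), it is approached by components of points $\mu_j$, which we may assume converge to some $\mu\in|\mathcal A|$. Then $\mu$ does not cross $\nu$. So its support is $\nu$, and $\nu\in\mathcal A$.

By Corollary 4.3, $u$ extends to $|\mathcal M_\infty|$. By continuity, it extends to some $|\mathcal M_j|$. ∎

**Lemma 5.3.** *Let $\mathcal A$ be stable, $d\ge n$, and $u\in H^d(|\mathcal A|)$. Let $\tau$ be a train track with $\dim P(\tau)\le d$. Then $u$ extends to $|\mathcal M|$ for some stable $\mathcal M\supset\mathcal A$ with $P(\tau)\subset|\mathcal M|$.*

*Proof.* Let $\mathcal P_0$ be the set of minimal laminations carried by $\tau$. Train paths lift to uniform quasi-geodesics, so being carried by $\tau$ is a closed condition on geodesics. Thus $\mathcal P_0$ satisfies (S1), and $|\mathcal P_0|=P(\tau)$.

By (1), we can write $\mathcal P=\langle\mathcal P_0\rangle=\mathcal P_0\sqcup\Gamma$, where $\Gamma$ consists of boundary curves not carried by $\tau$. By Lemma 4.1(a), $\mathcal P_0\cup\Gamma'$ satisfies (S1) for every $\Gamma'\subset\Gamma$. In particular, having a given $\delta\in\Gamma$ as a component is an open condition on $|\mathcal P|$.

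For a stable set $\mathcal S$, let $\mathcal S^+\supset\mathcal S$ be the stable set generated by all minimal laminations that fail to cross at least one member of $\mathcal S$. By (1) and Lemma 4.1(b), the sets $\mathcal S$ and $\mathcal S^+$ have the same filling members. So Corollary 4.3 extends $u$ to $|\mathcal A^{++}|$.

Put $\Gamma_1=\Gamma\cap\mathcal A^+$, and define compact sets
$$F_3=|\mathcal A^+|\cup|\mathcal P|,\qquad F_2=|\mathcal A^+|\cup|\mathcal P_0\cup\Gamma_1|,\qquad F_1=F_2\cap|\mathcal A^{++}|.$$
Then $|\mathcal A|\subset F_1\subset F_2\subset F_3$, and $u$ is already defined on $F_1$. A point with a component in $\mathcal A$ lies in $|\mathcal A^+|$, so $|\mathcal A\cup\mathcal P|\subset F_3$. It therefore suffices to extend $u$ to $F_3$ and take $\mathcal M=\mathcal A\cup\mathcal P$.

*From $F_1$ to $F_2$.* A point of $F_2\smallsetminus P(\tau)$ has a component in $\mathcal A^+$, so it lies in $|\mathcal A^{++}|$. Thus $F_2\smallsetminus F_1$ is an open subset of $P(\tau)$, and $H^{d+1}(F_2,F_1)=0$.

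*From $F_2$ to $F_3$.* For a nonempty set $\sigma\subset\Gamma$ of disjoint curves, let $S_\sigma\subset|\mathcal P|$ consist of the points whose components in $\Gamma$ are exactly the curves of $\sigma$. Then
$$F_3\smallsetminus F_2=\bigsqcup_{\sigma\not\subset\Gamma_1}S_\sigma,\qquad S_\sigma\cong\mathbb R^{\#\sigma-1}\times V_\sigma.$$
Here the first factor is the open simplex of weights on $\sigma$. The second is the cone $V_\sigma$ of measured laminations carried by $\tau$ and disjoint from $\sigma$, including $0$.

The cone $V_\sigma$ is convex in the weight coordinates of $\tau$. This is a case of Mirzakhani's convexity of intersection numbers, but here is a direct argument. Let $\mu_1,\mu_2\in V_\sigma$, and let a lift $\tilde\delta$ of a curve of $\sigma$ bound the half-planes $H_\pm\subset\mathbb H^2$. Let $w_\pm$ be the total weight placed on the lifted track by those lifted leaves of $\mu_1$ and $\mu_2$ that lie in $H_\pm$. It satisfies the switch conditions and is supported within bounded distance of $H_\pm$. So it defines a measured lamination whose leaves lie in $H_\pm$. The union of these two laminations has weights $w_++w_-$. It is therefore the lift of the lamination obtained by adding the weights of $\mu_1$ and $\mu_2$, and it does not cross $\tilde\delta$.

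Thus $V_\sigma$ is either a point or the open cone on a nonempty compact convex set. In the second case $H^*_c(V_\sigma)=0$. In both cases $H_c^{d+1}(S_\sigma)=0$, because $\#\sigma-1\le n\le d$.

The union of the strata with $\#\sigma\ge j$ is open in $F_3\smallsetminus F_2$. Each stratum with $\#\sigma=j$ is open in the union of the strata of that size. This finite filtration gives $H^{d+1}(F_3,F_2)=0$, so $u$ extends to $F_3$. ∎

**Theorem 5.4.** *For $0\le k\le\xi-1$, the space $\mathcal{EL}_k$ contains a compact set $K$ with $\widetilde H^k(K)\ne0$. In particular, $\dim\mathcal{EL}_k\ge k$.*

*Proof.* Put $d=2n-k\ge n$. A track of index $>k$ has $\dim P(\tau)\le d$. Let $E_1,E_2,\dots$ enumerate the sets $P(\tau)$ for such tracks, together with the sets $|\mathcal B_\gamma|$ for all curves $\gamma$.

Lemma 5.1 gives a stable set $\mathcal A_0$ and a class $0\ne u_0\in H^d(|\mathcal A_0|)$. We construct stable sets $\mathcal A_0\subset\mathcal A_1\subset\cdots$ and classes $u_j\in H^d(|\mathcal A_j|)$ such that $u_j$ extends $u_{j-1}$ and
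$$U_j:=\operatorname{int}|\mathcal A_j|\supset|\mathcal A_{j-1}|\cup E_j.$$
If $E_j=P(\tau)$, apply Lemma 5.3. If $E_j=|\mathcal B_\gamma|$, apply Corollary 4.3 to $\mathcal A_{j-1}\subset\mathcal A_{j-1}\cup\mathcal B_\gamma$. In either case, then apply Lemma 5.2.

The class $u_1$ is nonzero on the open set $U_1$, so it pairs nontrivially with some singular $d$-cycle there. This cycle bounds in no $U_j$. Hence it does not bound in
$$U=\bigcup U_j=\bigcup|\mathcal A_j|.$$
By Alexander duality in $S^{2n+1}$, the compact set $\widehat K=\mathcal{PML}\smallsetminus U$ satisfies $\widetilde H^k(\widehat K)\cong H_d(U)\neq0$.

A point of $\widehat K$ crosses every curve and is carried by no track of index $>k$. So forgetting the measure maps $\widehat K$ continuously onto a compact set $K\subset\mathcal{EL}_k$. Membership in $U$ depends only on the support, so each fibre of $\widehat K\to K$ is a full simplex of measures. The Vietoris–Begle theorem gives $\widetilde H^k(K)\cong\widetilde H^k(\widehat K)\ne0$. ∎

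## 6. Proof of the Theorem

Apply Proposition 2.4 to the identity map of $\mathcal C_k$, and combine it with Buyalo's theorem. This gives
$$\operatorname{cdim}\partial\mathcal C_k+1=\operatorname{asdim}\mathcal C_k.$$
Buyalo's theorem also embeds $\mathcal C_k$ in a product of that many trees. Fewer trees cannot suffice, because a product of $j$ trees has asymptotic dimension at most $j$.

By (B1), Proposition 2.4 also applies to $\mathcal C\to\mathcal C_k$. With Corollary 3.4 it gives $\operatorname{cdim}\partial\mathcal C_k\le D-1$. Together with (B3), this proves $\operatorname{asdim}\mathcal C_k\le\min\{k+1,D\}$.

Finally, $\mathcal{EL}_k\supset\mathcal{EL}_{\min\{k,\xi-1\}}$. So (B2) and Theorem 5.4 give $\dim\partial\mathcal C_k\ge\min\{k,\xi-1\}$. ∎
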